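# Anti-selfdual Connections on $S^1\times S^3$: the ADHM Construction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct all unitary instantons on $S^1\times S^3$, for every rank, every charge and every ratio of the two radii. Instantons of charge $k$ without flat summands correspond bijectively to gauge classes of regular solutions of a $q$-difference Nahm equation for four $k\times k$ matrices on an annulus. The rank is a winding number. In charge one the equation is solved by theta functions.

**Contents.** 1. Introduction. 2. The base space and the bundles. 3. The $q$-difference structure. 4. Instantons on $S^1\times S^3$. 5. Explicit families of instantons. Appendix A. The proof of Theorem 4.4.

## 1. Introduction

The anti-selfdual (ASD) equation has been solved constructively on few four-manifolds. On the four-sphere [1], on $\overline{\mathbb{CP}}{}^2$ [5] and on ALE spaces [12] it reduces to equations for matrices. For quotients of $\mathbb R^4$ by translations one has the Nahm transform [15, 7, 4]. The quotient by a dilation is the Hopf surface
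$$X=(\mathbb R^4\smallsetminus\{0\})/q^{\mathbb Z}\simeq S^1\times S^3,\qquad 0<q<1 .$$
It has no hyperkähler metric, so the usual Nahm transform does not apply. To our knowledge no construction of ADHM or Nahm type has been given for it.

Instantons on $X$ have been studied mainly through stable holomorphic bundles, by Braam and Hurtubise [3] for $\mathrm{SU}(2)$ and by Moraru [13] in higher rank. This describes the moduli spaces in a chosen complex structure, but recovering the connection still requires solving a nonlinear partial differential equation. The moduli spaces have a rich hypercomplex geometry [14]. They are also the proposed targets of the sigma model dual to string theory on $\mathrm{AdS}_3\times S^3\times S^3\times S^1$ [10, 17].

We give the construction and prove that it is complete. Put $p=q^{1/2}$. The data are four $k\times k$ matrices $b_\mu(z)$, holomorphic on $p\le|z|\le p^{-1}$ and Hermitian on the unit circle. On that circle they satisfy
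$$\{b_1,b_2\}+\{b_3,b_4\}=\{b_2,b_3\}+\{b_1,b_4\}=\{b_3,b_1\}+\{b_2,b_4\}=0,\tag{1.1}$$
where
$$\{b_\mu,b_\nu\}(z):=b_\mu(z/p)\,b_\nu(pz)-b_\nu(z/p)\,b_\mu(pz).$$
Let $\sigma_\mu$ be the quaternion units. The fibre of the bundle at $x$ consists of the $\mathbb C^k\otimes\mathbb C^2$-valued holomorphic functions on $1\le |z|\le q^{-1}$ that solve the linear equation
$$\sum\nolimits_\mu \big(b_\mu(z/p)\otimes\sigma_\mu^\dagger\big)\,w(z)=\sum\nolimits_\mu x_\mu\sigma_\mu^\dagger\,w(z/q),\qquad |z|=1.\tag{1.2}$$
The connection is obtained by orthogonal projection in $L^2$ of the unit circle. Theorem 4.4 states that, under two nondegeneracy conditions on the data, this produces every instanton of charge $k$ without flat summands, exactly once up to gauge equivalence. For $k=1$ and rank $N$ we solve (1.1) completely (Theorem 5.1). The solutions are
$$b(z)=\sum\nolimits_{n\in\mathbb Z}q^{n^2/2N}c_nz^n,\qquad c_n\in\mathbb C^4,\quad c_{-n}=\bar c_n,\quad c_{n+N}=\lambda c_n,\quad|\lambda|=1.\tag{1.3}$$

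The method resembles that of D'Andrea and Landi [8] for the quantum projective plane. They start from a matrix linear in $q$-commuting variables, with powers of $q$ placed so that its Gram matrix is diagonal. They normalize it by functional calculus and take the Grassmannian connection. Here the $q$-commutation lies in the data rather than the base space. Our matrix is linear in operators $B_\mu$ with $B_\mu U=qUB_\mu$, and the unitary $U$ makes the projection descend to $X$.

The proof of completeness follows the reciprocity principle of Nahm [15] and of Corrigan and Goddard [7]. The local spinor identities we use are those of that theory (see also [6]). Difference versions of Nahm's equations appear in the work of Braam and Austin [2] on hyperbolic monopoles. Kamata and Nakamula [11] used a $q$-lattice to obtain particular solutions on $\mathbb R^4$.

**Notations.** Repeated Greek indices are summed from $1$ to $4$. Inner products are linear in the second argument. We write $\mathbb T$ for the unit circle, $dm=dz/2\pi iz$ for its Haar measure, and $\mathbb A(s,t)=\{s\le|z|\le t\}$. Holomorphic on a closed set means holomorphic on a neighbourhood of it. For a matrix function $h$ we set $h^\star(z):=h(1/\bar z)^\dagger$.

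## 2. The base space and the bundles

### 2.1. The Hopf surface

Let $\Omega=\mathbb R^4\smallsetminus\{0\}$ and $r=|x|$. The metric $r^{-2}dx_\mu dx_\mu$ makes $X=\Omega/q^{\mathbb Z}$ the product of the unit three-sphere and a circle of length $-\log q$. Since the ASD equation is conformally invariant, we pull bundles back to $\Omega$ and compute with the flat metric.

Let $\sigma_1,\sigma_2,\sigma_3=\sigma_1\sigma_2\in\mathrm{SU}(2)$ be the imaginary quaternion units, $\sigma_4=1$ and $\mathbf x=x_\mu\sigma_\mu$. For a $2\times2$ matrix $a$ put $\tilde a=(\operatorname{tr}a)1-a$, so that $\tilde\sigma_\mu=\sigma_\mu^\dagger$. Then
$$\tilde\sigma_\mu\sigma_\nu+\tilde\sigma_\nu\sigma_\mu=2\delta_{\mu\nu},\qquad \tilde\sigma_\mu a\sigma_\mu=\sigma_\mu a\tilde\sigma_\mu=2\operatorname{tr}a,\qquad \tilde\sigma_\mu a\tilde\sigma_\mu=-2\tilde a .\tag{2.1}$$
An antisymmetric tensor $F_{\mu\nu}$ is ASD if $F_{12}+F_{34}=F_{23}+F_{14}=F_{31}+F_{24}=0$, that is, if
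$$F_{\mu\nu}\otimes\tilde\sigma_\mu\sigma_\nu=0.\tag{2.2}$$
The antisymmetric part of $\sigma_\mu\tilde\sigma_\nu$ is ASD.

### 2.2. Instantons and spinors

An *instanton* is a Hermitian bundle $E\to X$ with a unitary connection $\nabla$ whose curvature is ASD. Its *charge* is $k=c_2(E)[X]$. As $H^2(X)=0$, the charge is a positive multiple of the Yang–Mills energy. Thus $k\ge0$, with equality only for flat bundles.

The parallel sections over the simply connected space $\Omega$ span the largest flat summand of $E$. Hence every instanton is uniquely the sum of a flat bundle and an instanton *without flat summands*, that is, one with no nonzero parallel section over $\Omega$. The flat part is described by a conjugacy class of unitary matrices.

A spinor is a column of two sections of $E$. Put $D=\sigma_\mu\nabla_\mu$, $\tilde D=\tilde\sigma_\mu\nabla_\mu$ and $\square=\nabla_\mu\nabla_\mu$. The formal adjoint of $D$ is $-\tilde D$, and (2.2) gives
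$$\tilde DD=\square .\tag{2.3}$$
We call $\psi$ *harmonic* if $\tilde D\psi=0$.

### 2.3. Quasi-periodic sections

The operator $(\mathcal Uu)(x)=q^{-2}u(x/q)$ is unitary on $L^2(\Omega,E)$. For $z\in\mathbb C^\times$ let
$$\mathcal S_z=\{u\in C^\infty(\Omega,E):\mathcal Uu=zu\}.$$
If $z=q^a$, then $\mathcal S_z=r^{-2-a}C^\infty(X,E)$. One has $\nabla_\mu\mathcal S_z\subset\mathcal S_{qz}$ and $x_\mu\mathcal S_z\subset\mathcal S_{z/q}$. A family $u_z\in\mathcal S_z$ is called holomorphic if it is so as a map into $C^\infty(\Omega,E)$.

For $u'\in\mathcal S_{1/\bar z}$ and $u\in\mathcal S_z$ the density $\langle u',u\rangle\,d^4x$ descends to $X$. We set
$$(u',u)=\int_X\langle u',u\rangle\,d^4x .\tag{2.4}$$
For this pairing one can integrate by parts without boundary terms.

By Parseval's theorem, every $u\in L^2(\Omega,E)$ decomposes as
$$u=\int_{\mathbb T}u_z\,dm,\qquad u_z=\sum\nolimits_nz^{-n}\mathcal U^nu,\qquad \|u\|^2=\int_{\mathbb T}(u_z,u_z)\,dm .\tag{2.5}$$
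The series converges in $L^2(\mathbb T,L^2_{\rm loc})$, and every square integrable family with $\mathcal Uu_z=zu_z$ occurs. A spinor $\psi$ is harmonic if and only if almost all $\psi_z$ are.

**Lemma 2.1.** *Let $E$ have no flat summands. For $z$ in a neighbourhood of $\mathbb A(q^2,1)$ the map $\square:\mathcal S_{z/q^2}\to\mathcal S_z$ is bijective. Its inverse $G$ preserves holomorphic families.*

*Proof.* With $z=q^a$, the map is conjugate to $r^{a+2}\,\square\,r^{-a}$ on $C^\infty(X,E)$. This is a polynomial family of elliptic operators with the principal symbol of the Laplacian, so it has index zero. It is therefore enough to prove injectivity for $\gamma:=\operatorname{Re}a\in[0,2]$.

Let $\square u=0$ and write $u=r^{-\gamma}s$. Then $|s|$ descends to $X$, and
$$\tfrac12\,\partial_\mu\big(r^{-2\gamma}\partial_\mu|s|^2\big)=r^{-2\gamma}\big(|\nabla s|^2+\gamma(2-\gamma)r^{-2}|s|^2\big)\ge0 .$$
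The function $|s|^2$ attains its maximum on $\Omega$, so it is constant by the strong maximum principle. Hence $\nabla s=0$, and $s=0$. ∎

## 3. The $q$-difference structure

### 3.1. Nahm data

A *Nahm datum of size $k$* is a quadruple $b=(b_\mu)$ of $k\times k$ matrix functions, holomorphic on $\mathbb A(p,p^{-1})$, such that:

- **(N1)** $b_\mu^\star=b_\mu$;
- **(N2)** the equations (1.1) hold on $\mathbb T$;
- **(N3)** $\beta(z):=b_\mu(pz)\otimes\sigma_\mu$ is invertible for all $z\in\mathbb T$.

Its *degree* is minus the winding number of $\det\beta$ along $\mathbb T$. By (N1) we have $b_\mu(pz)^\dagger=b_\mu(z/p)$ on $\mathbb T$. So (N2) says that the Gram matrix of $\beta$ has the form
$$\beta^\dagger\beta=\kappa\otimes1,\qquad\kappa(z):=b_\mu(pz)^\dagger b_\mu(pz).\tag{3.1}$$

A *gauge transformation* is a $k\times k$ matrix function $g$, holomorphic on $\mathbb A(q,q^{-1})$, with $g^\star g=1$. It acts by
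$$b^g_\mu(z)=g(z/p)\,b_\mu(z)\,g(pz)^{-1}.$$
This preserves (N1)–(N3) and the degree.

Each point $y\in\Omega$ is a constant datum of size $1$ and degree $0$. We call $b$ *regular* if no gauge transform of it has such a constant as a diagonal block.

Gauge transformations will be produced with the following lemma.

**Lemma 3.1.** *Let $\hat E$ be a holomorphic vector bundle on $c<|z|<c^{-1}$. Suppose given a nondegenerate sesquilinear pairing $\hat E_{1/\bar z}\times\hat E_z\to\mathbb C$ that is holomorphic in $z$ and positive definite on $\mathbb T$. Then $\hat E$ has a holomorphic frame $e$ with $(e(1/\bar z),e(z))=1$.*

*Proof.* Holomorphic bundles on open Riemann surfaces are trivial [9, Thm. 30.4]. Take any frame $e$ and let $M(z)=(e(1/\bar z),e(z))$. Every smooth loop in $\mathrm{GL}_k(\mathbb C)$ is the product of a unitary loop and a smooth loop $h$ that extends holomorphically and invertibly to the unit disc [16, Thm. 8.1.1]. Applying this to $M^{1/2}$ gives $M=h^\dagger h$ on $\mathbb T$. The formula $h=(h^\star)^{-1}M$ continues $h$, invertibly, to $1\le|z|<c^{-1}$. The required frame is $eh^{-1}$. ∎

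### 3.2. The ADHM operator

Let $V=L^2(\mathbb T,\mathbb C^k)$, and let $U$ be multiplication by $z$. Let $T$ be the positive selfadjoint operator with $Tz^n=q^nz^n$. Its domain $\mathcal D$ is the Hardy space of $q<|z|<1$, and $(Tf)(z)=f(qz)$. We give $\mathcal D$ the graph norm, for which Laurent polynomials are dense. The operator $\Lambda=(1+T)^{-1}$ is an isomorphism from $V$ onto $\mathcal D$.

**Lemma 3.2.** *Let $M$ be an invertible real-analytic matrix function on $\mathbb T$. If $f$ is in the domain of $T$ and $Tf=Mf$, then $f$ is holomorphic on $\mathbb A(q,1)$.*

*Proof.* The function $f$ is the $L^2$ boundary value of a function holomorphic just inside $\mathbb T$. It is also the boundary value of $M(z)^{-1}f(qz)$, which is holomorphic just outside. So its Fourier coefficients decay exponentially in both directions. The same then holds for $Tf=Mf$. ∎

Given a Nahm datum, define $B_\mu:\mathcal D\to V$ by
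$$(B_\mu f)(z)=b_\mu(pz)f(qz).$$
If $b_\mu=\sum_nb_{\mu,n}z^n$, the $(m,n)$ matrix element of $B_\mu$ is $p^{m+n}b_{\mu,m-n}$. Hence $B_\mu$ is symmetric by (N1). Moreover
$$B_\mu U=q\,UB_\mu .\tag{3.2}$$
A gauge transformation acts on $V$ as a unitary that commutes with $U$ and preserves $\mathcal D$. It replaces $B_\mu$ by $gB_\mu g^{-1}$.

For $x\in\Omega$ set
$$\Delta(x)=(B_\mu-x_\mu)\otimes\sigma_\mu=\beta T-\mathbf x\;:\;\mathcal D\otimes\mathbb C^2\to V\otimes\mathbb C^2 .$$
We also use the bounded operators $A_\mu(x)=(B_\mu-x_\mu)\Lambda$ and $A(x)=\Delta(x)\Lambda$.

**Lemma 3.3.** *If $b$ has degree $N$, then $A(x)$ is Fredholm of index $-N$, and*
$$A(x)^\dagger A(x)=H(x)\otimes1,\qquad H:=A_\mu^\dagger A_\mu .\tag{3.3}$$

*Proof.* Since the $B_\mu$ are symmetric, the part of $\langle(B_\mu-x_\mu)f',(B_\nu-x_\nu)f\rangle$ that is antisymmetric in $\mu,\nu$ does not depend on $x$. It equals $\frac12\langle Tf',\{b_\mu,b_\nu\}Tf\rangle$, which is ASD. Now (2.1) and (2.2) give (3.3).

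Let $Q_+$ and $Q_-$ project on the nonnegative and the negative Fourier modes, and write $\equiv$ for equality modulo compact operators. Then $\Lambda\equiv Q_+$, $T\Lambda\equiv Q_-$ and $[Q_\pm,\beta]\equiv0$. Thus
$$A(x)\equiv Q_-\beta Q_--\mathbf x\,Q_+,\qquad H(x)\equiv Q_-\kappa Q_-+r^2Q_+ .\tag{3.4}$$
By the Toeplitz index theorem, $Q_-\beta Q_-$ is Fredholm on the range of $Q_-$, with index the winding number of $\det\beta$. ∎

**Proposition 3.4.** *The following are equivalent:*

1. *$b$ is regular;*
2. *there are no $y\in\Omega$ and $0\ne f\in\mathcal D$ with $B_\mu f=y_\mu f$ for all $\mu$;*
3. *$\Delta(x)$ is injective for all $x\in\Omega$.*

*Proof.* Conditions 2 and 3 are equivalent by (3.3). A constant block gives a constant joint eigenvector, so 2 implies 1.

Conversely, let $f$ be a joint eigenvector of norm one. For $s\in\mathbb C^2$ we have $T(f\otimes s)=\beta^{-1}\mathbf y(f\otimes s)$, so $f$ is holomorphic on $\mathbb A(q,1)$ by Lemma 3.2. The relation $y_\mu f(z)=b_\mu(pz)f(qz)$ continues it to $\mathbb A(q,q^{-1})$.

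By (3.2), $U^nf$ is a joint eigenvector with eigenvalue $q^ny$. These vectors are therefore mutually orthogonal, which means that $f^\star f=1$. Apply Lemma 3.1 to the bundle $\ker f^\star$ with the standard pairing. This completes $f$ to a matrix $g^{-1}=(f,f_2,\dots,f_k)$ with $g$ a gauge transformation. The first column of $b^g_\mu$ is $(y_\mu,0,\dots,0)^t$, and by (N1) the first row is its transpose. So $b$ is not regular. ∎

## 4. Instantons on $S^1\times S^3$

### 4.1. The Grassmannian connection

Let $b$ be regular of degree $N$. Then $H(x)$ is invertible, and we put
$$P(x)=1-A(x)H(x)^{-1}A(x)^\dagger,\qquad R(x)=\Lambda H(x)^{-1}\Lambda .$$
Here $P(x)$ is the orthogonal projection on the complement of the range of $\Delta(x)$, and has rank $N$. The operator $R(x):V\to\mathcal D$ is characterized by
$$\big\langle(B_\mu-x_\mu)u,(B_\mu-x_\mu)R(x)f\big\rangle=\langle u,f\rangle\qquad\text{for all }u\in\mathcal D .\tag{4.1}$$
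Both depend smoothly on $x$. From (3.2),
$$P(qx)=UP(x)U^{-1},\qquad R(qx)=q^{-2}UR(x)U^{-1}.\tag{4.2}$$
Identify the range of $P(x)$ with that of $P(qx)$ by means of $U$. This defines a Hermitian bundle $\mathcal E(b)$ of rank $N$ on $X$, with connection $\nabla=P\circ d$. Gauge equivalent data give isomorphic bundles with connection.

**Proposition 4.1.** *$\mathcal E(b)$ is an instanton, with curvature*
$$F=P\,(R\otimes d\mathbf x\wedge d\tilde{\mathbf x})\,P .$$
*Its fibre at $x$ is the space of solutions of (1.2) that are holomorphic on $\mathbb A(1,q^{-1})$.*

*Proof.* From $PA=0$ and $dA=-\Lambda\otimes d\mathbf x$ we get
$$P\,dP=P(\Lambda\otimes d\mathbf x)H^{-1}A^\dagger .\tag{4.3}$$
Insert this and its adjoint in $F=P\,dP\wedge dP\,P$, and use (3.3). The result is the stated formula, and $d\mathbf x\wedge d\tilde{\mathbf x}$ is ASD.

A vector $w$ is orthogonal to the range of $\beta T-\mathbf x$ exactly when $h=\beta^\dagger w$ lies in the domain of $T$ and $Th=\tilde{\mathbf x}w$. In that case $h$ is holomorphic on $\mathbb A(q,1)$ by Lemma 3.2. Hence $w(z)=\tilde{\mathbf x}^{-1}h(qz)$ is holomorphic on $\mathbb A(1,q^{-1})$, and $\tilde{\mathbf x}w(z/q)=\beta(z)^\dagger w(z)$ on $\mathbb T$. This is (1.2). The steps are reversible. ∎

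### 4.2. The Nahm datum of an instanton

Let $E\ne0$ be an instanton of charge $k$ without flat summands, and put
$$\hat E_z=\{\psi\in\mathcal S_z^{\oplus2}:\tilde D\psi=0\}.$$

**Lemma 4.2.** *Near $\mathbb A(q,q^{-1})$ the spaces $\hat E_z$ form a holomorphic bundle of rank $k$. It has a holomorphic frame $e(z)$, a row of $k$ spinors, with $(e(1/\bar z),e(z))=1$.*

*Proof.* By Lemma 2.1 and (2.3), the map $\tilde D:\mathcal S_z^{\oplus2}\to\mathcal S_{qz}^{\oplus2}$ has the right inverse $DG$. It has the symbol of a chiral Dirac operator on $X$ twisted by $E$. Its index is $\pm k$ by the Atiyah–Singer theorem, and so is $k$ by surjectivity. Thus
$$\Pi=1-DG\tilde D$$
is a holomorphic family of idempotents of rank $k$, with ranges $\hat E_z$.

For $\psi'\in\hat E_{1/\bar z}$ and $u\in\mathcal S_z^{\oplus2}$, integration by parts gives $(\psi',\Pi u)=(\psi',u)$. So the pairing (2.4) is nondegenerate on $\hat E$, and Lemma 3.1 applies. ∎

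For $z$ near $\mathbb A(p,p^{-1})$ define
$$b_\mu(z)=\big(e(p/\bar z),\,x_\mu\,e(pz)\big).\tag{4.4}$$
Another choice of frame changes $b$ by a gauge transformation.

Since $e(z)b_\mu(pz)=\Pi\,x_\mu e(qz)$, we have
$$e(z)\,b_\mu(pz)=x_\mu e(qz)-D\tilde\sigma_\mu Ge(qz),\qquad z\in\mathbb A(1,q^{-1}).\tag{4.5}$$
Multiply on the left by $\tilde\sigma_\mu$ and sum. By (2.1) the right side becomes
$$\tilde{\mathbf x}\,e(qz)+2\tilde DGe(qz)=\square\big(\tilde{\mathbf x}\,Ge(qz)\big).$$
For $z\in\mathbb T$ we may apply $G$, and obtain
$$\tilde\sigma_\mu\,Ge(z)\,b_\mu(pz)=\tilde{\mathbf x}\,Ge(qz).\tag{4.6}$$

For $f\in V$ define the smooth spinors
$$\psi_f=\int_{\mathbb T}e(z)f(z)\,dm,\qquad\chi_f=\int_{\mathbb T}Ge(z)f(z)\,dm .$$
Then $\square\chi_f=\psi_f$, and $\chi_f(x)$ depends continuously on $f\in V$. By (2.5), the map $f\mapsto\psi_f$ is a unitary from $V$ onto the space of $L^2$ harmonic spinors on $\Omega$. It takes $U$ to $\mathcal U$.

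Integrate (4.6) against $f(qz)$, with $f$ a Laurent polynomial, and move the contour on the right side. This gives
$$\tilde\sigma_\mu\,\chi_{(B_\mu-y_\mu)f}=(\tilde{\mathbf x}-\tilde{\mathbf y})\,\chi_f\qquad(y\in\mathbb R^4).\tag{4.7}$$
By continuity (4.7) holds for all $f\in\mathcal D$.

**Proposition 4.3.** *The functions (4.4) form a regular Nahm datum $\mathcal N(E)$ of size $k$.*

*Proof.* Condition (N1) is immediate from (4.4).

Let $z\in\mathbb T$ and $\psi=e(qz)$. On $\mathcal S_z^{\oplus2}$ the projection $\Pi$ is orthogonal. By (4.5) and integration by parts,
$$b_\mu(pz)^\dagger b_\nu(pz)=(x_\mu\psi,\Pi x_\nu\psi)=(x_\mu\psi,x_\nu\psi)+(\psi,\sigma_\mu\tilde\sigma_\nu G\psi).$$
The first term is symmetric in $\mu,\nu$, and the antisymmetric part of the second is ASD. This is (N2).

If $\beta(z)$ were singular, (3.1) would give $\xi\ne0$ with $b_\mu(pz)\xi=0$ for all $\mu$. Then $Ge(qz)\xi=0$ by (4.6), which is impossible. This is (N3).

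Finally, if $B_\mu f=y_\mu f$ for all $\mu$, then $\chi_f=0$ by (4.7). Hence $\psi_f=0$ and $f=0$. So $b$ is regular by Proposition 3.4. ∎

### 4.3. The correspondence

We can now state the main result.

**Theorem 4.4.** *Let $0<q<1$ and $k,N\ge1$. The maps $\mathcal E$ and $\mathcal N$ are mutually inverse bijections between*

- *gauge classes of regular Nahm data of size $k$ and degree $N$, and*
- *isomorphism classes of instantons on $X$ of charge $k$ and rank $N$ without flat summands.*

*Both maps respect direct sums.*

*Proof.* The two computations needed are carried out in Appendix A. Proposition A.3 shows that $\mathcal E(\mathcal N(E))\simeq E$. In particular the degree of $\mathcal N(E)$ is the rank of $E$. Corollary A.6 shows that $\mathcal E(b)$ is nonzero and has no flat summands. Proposition A.8 shows that $\mathcal N(\mathcal E(b))$ is gauge equivalent to $b$. In particular the charge of $\mathcal E(b)$ is the size of $b$. Compatibility with direct sums is clear from the definitions. ∎

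Call a datum *indecomposable* if it is not gauge equivalent to a direct sum of two smaller ones. An indecomposable datum that is not regular is equivalent to a constant, and so has degree zero. This gives the following.

**Corollary 4.5.** *Irreducible non-flat instantons on $X$ correspond bijectively to gauge classes of indecomposable Nahm data of nonzero degree.*

**Remark 4.6.** The name of (1.1) comes from a formal limit, which we do not use. Put $q=e^{-\epsilon}$, $z=e^{i\theta}$ and $b_\mu=\delta_{\mu4}+\epsilon\,T_\mu(\theta)$. The terms of order $\epsilon^2$ in (1.1) are Nahm's equations, $iT_1'+[T_4,T_1]=[T_2,T_3]$ and its cyclic permutations.

## 5. Explicit families of instantons

### 5.1. All one-instantons

An instanton of charge one has no flat summands exactly when it is irreducible. Its rank is at least two, since ASD line bundles on $X$ are flat.

**Theorem 5.1.** *Let $N\ge2$. The irreducible instantons of rank $N$ and charge one are the bundles $\mathcal E(b)$, where $b$ is a $\mathbb C^4$-valued series (1.3) that does not vanish on the circle $|z|=p$. Two such series give isomorphic instantons if and only if they differ by a factor in $q^{\mathbb Z}$.*

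*Proof.* Let $b$ be a datum of size one and degree $N$. For $z\in\mathbb T$ let $u=b(pz)\in\mathbb C^4$. Then $\det\beta=u_\mu u_\mu$, and (N2) says that the real two-form $\omega=\operatorname{Re}u\wedge\operatorname{Im}u$ is ASD. Since $\omega\wedge\omega=0$, this forces $\omega=0$. Therefore
$$b(z/p)=\ell(z)\,b(pz),\qquad\ell=|u|^2/\det\beta .\tag{5.1}$$
The function $\ell$ is real-analytic on $\mathbb T$, has modulus one, and has winding number $N$.

Write $\ell=z^N\exp(i\sum\alpha_nz^n)$. Write a gauge transformation as $g=z^m\exp(i\sum\varphi_nz^n)$. Both sums are real on $\mathbb T$. The transformation multiplies $\ell$ by $g(z/q)g(qz)g(z)^{-2}$, so it acts by
$$\alpha_n\mapsto\alpha_n+(p^n-p^{-n})^2\varphi_n .$$
Choose $\varphi_n=-\alpha_n(p^n-p^{-n})^{-2}$ for $n\ne0$. Then $\varphi_n=O(q^{|n|}|\alpha_n|)$, so $g$ is holomorphic on $\mathbb A(q,q^{-1})$.

We may thus assume that $\ell=\lambda z^N$, and the constant $\lambda$ is gauge invariant. The remaining transformations are $g=e^{i\varphi_0}z^m$, which multiply $b$ by $q^{-m}$. In terms of the Laurent coefficients $b^{(n)}$, equation (5.1) now reads
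$$b^{(n)}=\lambda\,q^{\,n-N/2}\,b^{(n-N)} .$$
Together with (N1), this is (1.3).

Conversely, a series (1.3) satisfies (N1), and satisfies the first equation in (5.1) with $\ell=\lambda z^N$. So (N2) holds and $\det\beta=\bar\lambda z^{-N}|u|^2$. If $b$ does not vanish on $|z|=p$, it is a datum of size one and degree $N\ne0$, hence regular. Theorem 4.4 completes the proof. ∎

**Remark 5.2.** For fixed $\lambda$ the series (1.3) form a real vector space of dimension $4N$. Their components are real sections of a line bundle of degree $N$ on $\mathbb C^\times/q^{\mathbb Z}$, which has no base points for $N\ge2$. Vanishing at a given point of $|z|=p$ therefore imposes four real conditions. So one-instantons are parametrized by a bundle over the circle with fibre
$$(\mathbb R^{4N}\smallsetminus\{0\})/q^{\mathbb Z}\simeq S^1\times S^{4N-1},$$
with a closed subset of codimension at least three removed. For $\mathrm{SU}(2)$ the moduli space was described holomorphically in [3].

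### 5.2. Examples in any charge

Let $h=h^\star$ be a $k\times k$ Laurent polynomial that is invertible on $|z|=p$. Then $(0,0,0,h)$ is a Nahm datum. By the argument principle, its degree is the number of zeros of $\det h$ in $p<|z|<p^{-1}$. Whenever it is regular it gives an instanton of charge $k$.

For instance, $h=z+t+z^{-1}$ with $t$ real and $|t|<p+p^{-1}$ gives a family of one-instantons of rank two. Their only nonzero ADHM operator is the Jacobi matrix
$$B_4z^n=q^{n+\frac12}z^{n+1}+t\,q^nz^n+q^{n-\frac12}z^{n-1}.$$

## Appendix A. The proof of Theorem 4.4

### A.1. Recovering the instanton

Let $E$ be as in Sec. 4.2, and put $b=\mathcal N(E)$ and $E'=\mathcal E(b)$. For $w=(w_1,w_2)^t\in V\otimes\mathbb C^2$ let $\underline w$ be the row $(w_2,-w_1)$. For a $2\times2$ matrix $a$ one has $\underline{aw}=\underline w\,\tilde a$.

Applying $\psi$ and $\chi$ to the two entries of $\underline w$ gives $2\times2$ matrices of sections of $E$. We put
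$$W=\psi_{\underline w},\qquad\phi_w=\operatorname{tr}\chi_{\underline w}.$$
Thus $\|W\|=\|w\|$ and $\square\phi_w=\operatorname{tr}W$.

Since $Ge(z)\in\mathcal S_{z/q^2}$, we have $\phi_w(x/q)=\phi_{Uw}(x)$. It follows that $r|\nabla\phi_w|$ is bounded. By the Riemann–Lebesgue lemma, $\phi_w\to0$ as $r\to0$ and as $r\to\infty$.

**Lemma A.1.** *For every $w$ one has $\phi_w(y)=\phi_{P(y)w}(y)$. If $w\in E'_y$, then*
$$W(\mathbf x-\mathbf y)=2\,\sigma_\mu\nabla_\mu\phi_w .\tag{A.1}$$

*Proof.* If $w=\Delta(y)f$, then (4.7) gives $\phi_w=\operatorname{tr}\big((\tilde{\mathbf x}-\tilde{\mathbf y})\chi_{\underline f}\big)$, which vanishes at $y$. This proves the first claim.

For $w\in E'_y$, equation (1.2) reads
$$b_\mu(z/p)\,\underline w(z)\,\sigma_\mu=\underline w(z/q)\,\mathbf y\qquad(z\in\mathbb T).$$
Evaluate (4.5) at $z/q$, multiply on the right by $\underline w(z)\sigma_\mu$, and use (2.1). This gives
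$$e(z/q)\,\underline w(z/q)\,\mathbf y=e(z)\,\underline w(z)\,\mathbf x-2\sigma_\mu\nabla_\mu\operatorname{tr}\big(Ge(z)\,\underline w(z)\big).$$
Integrate over $\mathbb T$. Since $e\,\underline w$ is holomorphic on $\mathbb A(1,q^{-1})$, the left side gives $W\mathbf y$. ∎

**Lemma A.2.** *If $w\in E'_y$, then $\|w\|=4\pi|\phi_w(y)|$.*

*Proof.* Write $\phi=\phi_w$ and $\rho=|x-y|$. From (A.1),
$$|W|^2=8\rho^{-2}|\nabla\phi|^2,\qquad\square\phi=\operatorname{tr}W=4\rho^{-2}(x_\mu-y_\mu)\nabla_\mu\phi .$$
The second relation says that $\nabla_\mu(\rho^{-4}\nabla_\mu\phi)=0$ away from $y$. Hence the vector field
$$J_\mu=\rho^{-2}\partial_\mu|\phi|^2-2\rho^{-4}(x_\mu-y_\mu)|\phi|^2$$
has divergence $2\rho^{-2}|\nabla\phi|^2=\frac14|W|^2$.

Now $J=O(r^{-1})$ at the origin and $J=o(r^{-3})$ at infinity. So in the divergence theorem only a small sphere around $y$ contributes. Its contribution tends to $4\pi^2|\phi(y)|^2$. ∎

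**Proposition A.3.** *The map $j_y(w)=4\pi\phi_w(y)$ is an isomorphism of instantons $E'\to E$.*

*Proof.* The map $j$ is smooth. It descends to $X$ because $\phi_{Uw}(qy)=\phi_w(y)$, and it is isometric by Lemma A.2.

For $w\in E'_y$ the section $x\mapsto P(x)w$ has zero covariant derivative at $y$. By Lemma A.1 its image under $j$ is $4\pi\phi_w$, whose covariant derivative at $y$ vanishes by (A.1). Such sections span $E'$ near $y$, so $j$ is parallel.

Therefore $E=j(E')\oplus E''$ as instantons. By Lemma A.1 every $\phi_w$ takes values in $j(E')$. The same is then true of every $\chi_f$, and of every $\psi_f=\square\chi_f$. So $E''$ has no nonzero $L^2$ harmonic spinors on $\Omega$. If $E''$ were nonzero it would have no flat summands, hence positive charge, and Sec. 4.2 would provide such spinors. Thus $E''=0$. ∎

### A.2. Recovering the datum

Now let $b$ be any regular datum of size $k\ge1$, and $E=\mathcal E(b)$. Let $s_1,s_2$ be the standard basis of $\mathbb C^2$. For $f\in V$ define spinors with values in $E$ by
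$$\eta_f(x)=\frac1{4\pi}\begin{pmatrix}P(x)(f\otimes s_2)\\-P(x)(f\otimes s_1)\end{pmatrix},\qquad\zeta_f(x)=-4\,\eta_{R(x)f}(x).$$
Replacing $s_i$ by $as_i$ in the first formula multiplies $\eta_f$ by $\tilde a$. The spinor $\eta_f$ is bounded. By (4.2), $\zeta_{Uf}=\mathcal U\zeta_f$.

**Lemma A.4.** *For $f\in V$,*
$$\tilde D\zeta_f=0,\qquad|\zeta_f|^2=-\frac1{4\pi^2}\,\partial_\nu\partial_\nu\langle f,Rf\rangle .\tag{A.2}$$
*For $f\in\mathcal D$,*
$$\zeta_{B_\mu f}=x_\mu\zeta_f-D\tilde\sigma_\mu\eta_f .\tag{A.3}$$

*Proof.* For $f\in\mathcal D$ one has $A^\dagger(f\otimes s)=\Lambda(B_\lambda-x_\lambda)f\otimes\tilde\sigma_\lambda s$. So (4.3) gives
$$\nabla_\nu\eta_f=\sigma_\lambda\tilde\sigma_\nu\,\eta_{R(B_\lambda-x_\lambda)f}.\tag{A.4}$$
By (2.1), $\sigma_\nu\tilde\sigma_\mu\sigma_\lambda\tilde\sigma_\nu=4\delta_{\mu\lambda}$. Hence $D\tilde\sigma_\mu\eta_f=4\eta_{R(B_\mu-x_\mu)f}$, which is (A.3).

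For $f\in V$ put $h=Rf\in\mathcal D$ and $h_\nu=(B_\nu-x_\nu)h$. Differentiating (4.1) gives $\partial_\nu h=2Rh_\nu$. By (A.4) and (2.1),
$$-\tfrac14\tilde D\zeta_f=\tilde\sigma_\nu\sigma_\lambda\tilde\sigma_\nu\,\eta_{Rh_\lambda}+2\tilde\sigma_\nu\,\eta_{Rh_\nu}=0 .$$

Finally, the definition of $P$ and the formula for $A^\dagger$ give
$$\pi^2|\zeta_f|^2=\sum\nolimits_i\|P(h\otimes s_i)\|^2=2\|h\|^2-2\langle h_\nu,Rh_\nu\rangle .$$
On the other hand $\partial_\nu\langle f,Rf\rangle=2\langle h,h_\nu\rangle$, so
$$\partial_\nu\partial_\nu\langle f,Rf\rangle=8\langle h_\nu,Rh_\nu\rangle-8\|h\|^2 .$$
Comparing the two proves the second identity in (A.2). ∎

**Lemma A.5.** *For all $f\in V$ one has $\|\zeta_f\|_{L^2(\Omega)}=\|f\|$.*

*Proof.* By (3.4), $R(x)\equiv r^{-2}Q_+$. By (4.2),
$$q^{-2n}\langle f,R(q^{-n}x)f\rangle=\langle U^nf,R(x)U^nf\rangle .$$
Since $U^nf\to0$ weakly, this tends to $r^{-2}\|f\|^2$ as $n\to+\infty$, and to $0$ as $n\to-\infty$. It is bounded on compact subsets of $\Omega$, uniformly in $n$.

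Let $\vartheta$ be a smooth nonincreasing function of $r$, equal to $1$ near the origin and to $0$ near infinity. Multiply the second identity in (A.2) by $\vartheta(q^nx)-\vartheta(q^{-n}x)$, which increases to $1$ on $\Omega$. Integrate by parts, rescale each of the two terms, and let $n\to\infty$. We obtain
$$\|\zeta_f\|^2=-\frac{\|f\|^2}{4\pi^2}\int r^{-2}\,\partial_\nu\partial_\nu\vartheta\;d^4x=\|f\|^2,$$
because $-1/(4\pi^2r^2)$ is the fundamental solution of the Laplacian. ∎

**Corollary A.6.** *$\mathcal E(b)$ is nonzero and has no flat summands.*

*Proof.* It is nonzero by Lemma A.5. Let $s$ be a parallel section over $\Omega$. The two components of $\langle s,\zeta_f\rangle$ are square integrable harmonic functions on $\Omega$. By the mean value inequality they are $o(r^{-2})$ at the origin and at infinity. Comparison with multiples of $r^{-2}$ and the maximum principle show that they vanish. So $s(x)$ is orthogonal to $R(x)V\otimes\mathbb C^2$. This space is dense, since $R(x)$ is selfadjoint and injective. Hence $s=0$. ∎

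We can therefore form $b'=\mathcal N(E)$, and we mark with a prime the objects attached to it. By Lemmas A.4 and A.5 there is an isometry
$$g:V\to V',\qquad\zeta_f=\psi_{gf}.$$
It intertwines the multiplications by $z$, so it is multiplication by a measurable matrix function on $\mathbb T$.

**Lemma A.7.** *The operator $g^\dagger$ maps $\mathcal D'$ into $\mathcal D$, and $g^\dagger B'_\mu=B_\mu g^\dagger$ on $\mathcal D'$.*

*Proof.* Let $f'$ be a Laurent polynomial. In the definition of $\psi_{f'}$ move the contour to $|z|=q^{-1}$, or to $|z|=q^{1+\epsilon}$ with $\epsilon>0$ small. This gives
$$|\psi_{f'}|\le C\min(r^{-1},r^{-3-\epsilon}).\tag{A.5}$$

By the definition of $\zeta_f$ we can write $\langle\zeta_f(x),\psi_{f'}(x)\rangle=\langle f,R(x)v(x)\rangle$, where $v:\Omega\to V$ is continuous and $\|v\|\le|\psi_{f'}|$. From (4.2) and $TU=qUT$ we get
$$\|R(x)\|\le Cr^{-2},\qquad\|TR(x)\|\le Cr^{-1}.$$
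By (A.5), the integral $g^\dagger f'=\int R(x)v(x)\,d^4x$ therefore converges absolutely in $\mathcal D$.

Next, $x_\mu\psi_{f'}=\int_{\mathbb T}x_\mu e(qz)f'(qz)\,dm$. So for $f\in\mathcal D$, equations (2.5) and (4.4) give
$$\langle gf,B'_\mu f'\rangle=\langle\zeta_f,x_\mu\psi_{f'}\rangle .$$
Insert (A.3) on the right side. The term containing $D\tilde\sigma_\mu\eta_f$ integrates to zero, because $\psi_{f'}$ is harmonic, $\eta_f$ is bounded, and $r^3|\psi_{f'}|\to0$ at both ends. Thus
$$\langle f,g^\dagger B'_\mu f'\rangle=\langle\zeta_{B_\mu f},\psi_{f'}\rangle=\langle B_\mu f,g^\dagger f'\rangle=\langle f,B_\mu g^\dagger f'\rangle .$$

This proves the claim on Laurent polynomials. Since $\Delta(x)$ is bounded below on $\mathcal D\otimes\mathbb C^2$, the relation $\Delta(x)g^\dagger=g^\dagger\Delta'(x)$ shows that $g^\dagger$ is bounded for the graph norms. The claim follows by density. ∎

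**Proposition A.8.** *The function $g$ is a gauge transformation, and $b'=b^g$.*

*Proof.* By Lemma A.7, the isometry $g\otimes1$ maps the range of $P(x)$ into that of $P'(x)$. The two ranges have the same dimension by Proposition A.3, so it maps one onto the other.

Suppose $f'\perp gV$. Then $P'(x)(f'\otimes s)=0$ for all $x$ and $s$. Lemma A.1 gives $\chi_{f'}=0$, whence $f'=0$. So $g$ is unitary, and $b'$ has size $k$.

It follows that $g^\dagger$ maps the range of $\Delta'(x)$ onto that of $\Delta(x)$. Since $\Delta(x)$ is injective, $g^\dagger\mathcal D'=\mathcal D$. In particular the columns of both $g$ and $g^\dagger$ belong to $\mathcal D$. So $g$ is holomorphic on $q<|z|<q^{-1}$, and $g^\star g=1$.

Apply $B'_\mu g=gB_\mu$ to constant functions. We get
$$(Tg)\otimes1=\beta'^{-1}(g\otimes1)\beta\qquad\text{on }\mathbb T .$$
Hence $Tg$ is real-analytic, so $g$ extends across $|z|=q$. The same argument for $g^\dagger$ extends $g$ across $|z|=q^{-1}$. Finally $b'_\mu(pz)g(qz)=g(z)b_\mu(pz)$ on $\mathbb T$, and analytic continuation gives $b'=b^g$. ∎
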